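\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{prop}{Proposition}
\newtheorem{lma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bT}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fB}{\mathfrak B}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\Tv}{T^{\mathrm{vir}}}
\newcommand{\dl}{\langle\!\langle}
\newcommand{\dr}{\rangle\!\rangle}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}

\title{Hamiltonian torsion and two-point Gromov--Witten invariants}
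\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Atallah and Shelukhin conjectured that a closed symplectic manifold with a non-trivial Hamiltonian diffeomorphism of finite order has a non-zero genus zero Gromov--Witten invariant with a point constraint and some number of further constraints. We prove that one further constraint always suffices, which is optimal. Hence every such manifold is strongly uniruled, and in dimension $2n$ it has a spherical class of positive area with Chern number between $2$ and $n+1$. No monotonicity or semi-positivity is assumed. The proof combines $p$-fold covers of invariant sections, the integrality of an equivariant orbifold index, and Hensel's lemma.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}

Many closed symplectic manifolds have no \emph{Hamiltonian torsion}, that is, no non-trivial Hamiltonian diffeomorphism of finite order. Polterovich \cite{Po} discovered this for symplectically aspherical manifolds. Atallah and Shelukhin \cite{AS} proved it for Calabi--Yau and negative monotone manifolds. For monotone manifolds they showed that torsion deforms quantum Steenrod powers of the class $\mu$ dual to a point, and so forces a holomorphic sphere through every point. They conjectured \cite[Conjecture 1]{AS} that every closed symplectic manifold with Hamiltonian torsion is \emph{uniruled}: some rational genus zero invariant $\langle\mu,a_2,\dots,a_k\rangle_A$ with $A\ne0$ is non-zero.

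Bai, Shelukhin, Wilkins and Xu \cite[Theorem 1.3]{BSWX} recently extended the statement about Steenrod powers to all closed symplectic manifolds. Their conclusion concerns equivariant counts modulo $p$, and they leave the passage to ordinary Gromov--Witten invariants open \cite[Remark 1.4]{BSWX}. In the semi-positive case, Rezchikov \cite{Re} had shown that conclusions of this type force the rational quantum product to be deformed.

The model for the conjecture is McDuff's theorem that Hamiltonian $S^1$-manifolds are uniruled \cite{Mc2}. Her proof does not control the number $k$ of constraints. She asks whether such manifolds are \emph{strongly uniruled}, meaning that one can take $k\le3$, so that small quantum cohomology detects the invariant.

We prove the conjecture with $k=2$. The proof is by contradiction and gives no upper bound for the symplectic area of $A$.

\subsection{Main results}

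Throughout, $(M,\omega)$ is closed and connected, of dimension $2n$. Gromov--Witten invariants are the rational genus zero invariants defined by global Kuranishi charts \cite{AMS1,AMS2,HS}.

\subsubsection{Conditions in terms of Gromov--Witten invariants}

\begin{thm}\label{thm:main}
If $\Ham(M,\omega)$ contains a non-trivial element of finite order, then there are $A\in H_2(M;\Z)\setminus\{0\}$ and $a\in H^*(M;\Q)$ such that
\[\langle\mu,a\rangle_A\neq0.\]
\end{thm}

The number of constraints cannot be lowered, since all invariants $\langle\mu\rangle_A$ of $\C P^n$, $n\geq2$, vanish for dimension reasons. The divisor axiom gives the following consequence.

\begin{cor}
A closed symplectic manifold with Hamiltonian torsion is strongly uniruled. More precisely, $[\omega]*\mu\ne0$ in small quantum cohomology over the Novikov ring of $H_2(M;\Z)$.
\end{cor}

\subsubsection{Topological conditions}

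Uniruledness gives no a priori upper bound on the Chern number of the uniruling class, whereas Theorem \ref{thm:main} does. The next statement sharpens \cite[Corollary 2]{AS}. Its last assertion appears in \cite{AS} for monotone manifolds, in the form $\mu*\mu\neq0$.

\begin{cor}
If $(M,\omega)$ has Hamiltonian torsion, then there is a spherical class $A$ with
\[\omega(A)>0,\qquad 2\le c_1(A)\le n+1.\]
In particular the minimal Chern number is at most $n+1$. If it equals $n+1$, then $\langle\mu,\mu\rangle_A\ne0$ for some $A$.
\end{cor}

Indeed, for homogeneous $a$ the dimension formula gives $a\in H^{2c_1(A)-2}(M)$, and $a\notin H^0(M)$ by the fundamental class axiom. The upper bound is attained by $\C P^n$.

\subsubsection{Applications to group actions}

If all $\langle\mu,a\rangle_A$ vanish, then groups generated by torsion, such as $SL(k,\Z)$, have no non-trivial Hamiltonian actions on $M$. Neither do compact Lie groups, in which torsion is dense. In particular, the three statements above apply to all closed Hamiltonian $S^1$-manifolds.

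\subsubsection{Method of proof}

A diffeomorphism of order $d$ defines a Hamiltonian fibration over $\bP^1$ with an action of $\Z/d$. As in the invertibility of Seidel elements \cite{Se,LMP}, some count of invariant sections through a point is non-zero. These sections have positive vertical Chern number.

Following the idea of Mori's bend-and-break \cite{Mo}, we pull back by $z\mapsto z^p$ for a large prime $p$, so that the sections acquire many deformations. The trace of a deck transformation on the $K$-theoretic count of sections is $p$-integral. The pulled-back sections contribute a term to the fixed point formula which is not. This term must be compensated by spheres that break off at the point constraint.

We organize the fixed loci as Givental and Tonita do \cite{GT}, borrowing their terms head, stem and arm, and we use a weak form of the quantum Riemann--Roch theorem of Coates and Givental \cite{CG}. It turns out that the broken spheres enter only through two-point invariants. However, multiple covers shift these invariants to a non-zero point of big quantum cohomology, where they involve arbitrarily many constraints. The shift need not be $p$-integral, so we cannot simply subtract it. Instead, an approximation argument in the style of Greenberg \cite{Gr} gives an integral bulk deformation at which the shifted invariants vanish to high order. For related uses of $p$-fold covers and $p$-adic integrality, see \cite{BL,BPS}.

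\section{Preliminary material}

All curves are nodal of genus zero. From now on degrees of cohomology classes, ranks and dimensions are complex. Cohomology means \v Cech cohomology of the coarse space, over a field of characteristic zero.

\subsection{Spaces of domains}\label{sec:domains}

A \emph{base} is a finite disjoint union of stacks $\fB=[B/K_\C]$ carrying a family of curves $\cC$, where $B$ is a smooth quasi-projective variety and $K$ is a compact Lie group.

The basic example parametrizes $k$-pointed curves whose components have non-negative integer weights with sum $e$, where components of weight zero have at least three special points. A line bundle on such a curve is determined by its multidegree. Hence this stack is $[B/PGL_{e+1}]$, with $B$ the variety of non-degenerate stable maps of degree $e$ to $\bP^e$ \cite[\S6]{AMS1}. All curves below are weighted in this way. Products of bases are bases. So is the stack of objects of a base with an automorphism of given finite order, since it is a union of stacks $[B^h/K^h_\C]$ with $h\in K$.

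In a curve with two distinguished marked points $z_0,z_\infty$, the \emph{spine} is the chain of components joining them. The curve is \emph{$r$-symmetric} if it carries an action of $\Z/r$ which fixes $z_0,z_\infty$ and acts by one given faithful character on the tangent line at the $z_0$-end of every spine component. Further markings are free orbits, with no preferred point in the orbit. Everything off the spine is permuted freely, and every node can be smoothed equivariantly. The $r$-symmetric curves form a base.

A \emph{parametrization} is a map of degree one to $\bP^1$ taking $z_0,z_\infty$ to $0,\infty$. Parametrized $r$-symmetric curves form a $\C^*$-torsor over an open substack of the previous base. Without further markings, this new base has dimension zero. The derivative of the parametrization at $z_0$ vanishes exactly when there is a spine node over $0$, and likewise at $z_\infty$. Thus for parametrized curves the cotangent classes $\psi_0,\psi_\infty$ are sums of divisors of spine nodes.

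Let $s$ divide $r$. Where the weights on the spine are divisible by $s$, taking the quotient by $\Z/s$ defines a map $q$ to the base of $(r/s)$-symmetric curves. A cyclic cover totally ramified at $z_0,z_\infty$ and the spine nodes is unique up to its deck group, and a spine node $xy=t$ has quotient $x'y'=t^s$. So $q$ is a $\Z/s$-gerbe over a root stack along the divisors of spine nodes (cf.\ \cite{ACV}). In particular it is proper of degree $1/s$. For parametrized curves, where we also apply $z\mapsto z^s$ to $\bP^1$, it is proper of degree $1$.

\subsection{Virtual classes}\label{sec:virtual}

Let $X\to S$ be a fibration with fibre $M$ over a complex manifold, possibly a point. Equip $X$ with a tamed almost complex structure making the projection holomorphic, and with a closed integral two-form $\Omega$ which is positive on non-constant holomorphic spheres. \emph{Area} will mean $\Omega$-area. Suppose that a finite group acts on these data and on the fibres of $\cC\to\fB$, and that an equivariant holomorphic map $\cC\to S$ is given.

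The associated \emph{moduli space} $\cZ$ consists of pairs $(C,u)$, where $C\in\fB$ and $u\colon C\to X$ is an equivariant holomorphic lift whose area on each component equals the weight. For example, we obtain the spaces $\Mbar_k(A)$ of stable maps to $M$. Our moduli spaces are compact by Gromov's theorem. The one exception, in Proposition \ref{prop:seidel}, is proper over a disc, and there we use compactly supported classes.

We recall the global chart of \cite{AMS1,AMS2}. The pairs $(b,u)$ with $b\in B$ form a principal $K_\C$-bundle over $\cZ$. A reduction to $K$ is an equivariant map $\varrho$ from this bundle to $K_\C/K\cong i\mathfrak k$. Choose a finite-dimensional complex $K$-representation $W$ of invariant vertical inhomogeneous terms, supported away from the nodes, which spans the cokernels of the linearized operators along $\varrho^{-1}(0)$. Let $\cT$ be a small invariant neighbourhood of $\varrho^{-1}(0)$ in the space of equivariant solutions $(b,u,w)$ of $\bar\partial u+w=0$.

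The analytic input is that $\cT\to B$ is a topological submersion with a canonical fibrewise smooth structure, whose vertical tangent bundle is the kernel of the linearization; see \cite[\S6]{AMS1}, \cite[\S4]{AMS2}, \cite{Sw} and \cite[\S2.2]{HS}. Lifts and inhomogeneous terms are covered by Gromov's graph trick, and equivariant solutions form the fixed set of a fibrewise smooth action.

Extend $\varrho$ equivariantly to $\cT$. The zero set of $(w,\varrho)\colon\cT\to W\oplus i\mathfrak k$, divided by $K$, is $\cZ$. The virtual tangent class
\[\Tv=\operatorname{Ind}(D_u)+TB-\mathfrak k_\C\]
is made complex by deforming the linearized operator $D_u$ to its complex linear part. We write $\int_\cZ$ for integration over $[\cT/K]$ against the pulled-back Thom class.

\begin{lma}\label{lma:virtual}
The functional $\int_\cZ$ is independent of $B,K,\varrho,W$, and has the following properties.
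\begin{enumerate}[label=\textup{(V\arabic*)}]
\item Gysin maps $\iota_*$ of smooth divisors and boundary strata of $\fB$, and the excess intersection formula, pull back to $\cZ$. The integral of $\iota_*\beta$ is the integral of $\beta$ over the moduli space of the stratum. For curves glued at a node, this is the integral over the product against the diagonal of the manifold to which the node maps.
\item For the forgetful map $\pi\colon\Mbar_{k+1}(A)\to\Mbar_k(A)$ we have $\int\beta=\int\pi_*\beta$, where $\pi_*$ is integration over the fibres.
\item If $\cZ'$ consists of the pullbacks of the maps in $\cZ$ under a quotient map $q$ of Section \ref{sec:domains}, then $\int_{\cZ'}q^*\beta=\deg(q)\int_\cZ\beta$.
\item The fixed set in a chart of a symmetry $h$ of finite order, with the $h$-invariant part of the obstruction space, is a chart for the moduli space of $h$-equivariant maps.
\end{enumerate}
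\end{lma}

\begin{proof}
We use the doubling argument of \cite{AMS1}. Two choices of $\varrho$ are joined along geodesics of $K_\C/K$. The thickening for $W$ is cut out of the one for $W\oplus W'$ by the fibrewise submersion $w'$. Two presentations of $\fB$ are both dominated by $B\times_\fB B'$, with group $K\times K'$. With $W$ pulled back from $B$, the new thickening is open in a principal $K'_\C$-bundle over $\cT$. After division by $K'$ this becomes a vector bundle, with $\varrho'$ as its tautological section. So independence follows from multiplicativity of Thom classes.

The statements on Gysin maps hold because $\cT\to B$ is a submersion. For gluing, enlarge the spaces $W$ until evaluation at the node is a fibrewise submersion. The fibre product of the two charts is then a chart.

For (V2), pull the chart back to $\cC$, with zero inhomogeneous term on the new constant component. For (V3), choose $W$ supported away from the marked points and pull it back. Invariant solutions upstairs are then exactly the pullbacks of solutions downstairs, and the same holds for the linearized equations. So the thickened orbifolds are related by base change along $q$.

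For (V4), the invariant part of a surjective equivariant operator is surjective, and $(K_\C/K)^h=K^h_\C/K^h$.
\end{proof}

Properties (V1) and (V2) give the divisor and fundamental class axioms and the topological recursion relation in the usual way; see also \cite{Hi}.

\subsection{Descendants}\label{sec:desc}

Fix an integer $d\ge1$ and put $|A|=d\,\Omega(A)$. Let $\{e_\nu\}$ be a basis of $H^{\rm ev}(M;\Q)$, with dual basis $\{e^\nu\}$, and let $x=(x_\nu)$ be variables. For a field $\Bbbk$ of characteristic zero set
\[R=\Bbbk[x][[T]],\qquad\cH=H^{\rm ev}(M;\Q)\otimes R[[\psi]].\]
The ring $R$ is Noetherian and its ideals are $T$-adically closed. A series $\mathbf a\in\cH$ defines a class $\mathbf a_i$ at the $i$-th marked point, through the evaluation map and $\psi_i=c_1(L_i)$. We use the same subscripts for classes on other targets. All our insertions are even, so odd classes never contribute when a node is split.

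Call $\mathbf t\in\cH$ \emph{admissible} if modulo $T$ all its terms have degree at least $2$, where $\psi$ has degree $1$. For dimension reasons the sum over stable $(A,k)$
\[\dl\mathbf a,\mathbf a'\dr_{\mathbf t}=\sum_{A,k}\frac{T^{|A|}}{k!}\langle\mathbf a,\mathbf a',\underbrace{\mathbf t,\dots,\mathbf t}_{k}\rangle_A\]
then converges in $R$. Put $\tau(\mathbf t)=\sum_\nu\dl1,e^\nu\dr_{\mathbf t}\,e_\nu$. Let $I(\mathbf t)\subset R$ be the ideal generated by all $\dl\mu\psi^i,e_\nu\psi^j\dr_{\mathbf t}$.

We shall derive a contradiction from the hypothesis
\begin{equation}\tag{H}\label{H}
\langle\mu,a\rangle_A=0\quad\text{for all $a$ and all $A\neq0$.}
\end{equation}

\begin{lma}\label{lma:desc}
\textup{(a)} Under \eqref{H}, $\langle\mu\psi^i,a\psi^j\rangle_A=0$ for all $i,j,a$ and $A\ne0$.

\textup{(b) (Dijkgraaf--Witten \cite{DW})} For admissible $\mathbf t$ we have $\dl\mathbf a,\mathbf a'\dr_{\mathbf t}=\dl\mathbf a,\mathbf a'\dr_{\tau(\mathbf t)}$.
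\end{lma}

\begin{proof}
(a) We use induction on $i+j$. Since $\Omega\mu=0$, the divisor axiom and the inductive hypothesis give
\[\Omega(A)\langle\mu\psi^i,a\psi^j\rangle_A=\langle\Omega,\mu\psi^i,a\psi^j\rangle_A.\]
If $i>0$, topological recursion at the second point writes this as a combination of the numbers $\langle\mu\psi^{i-1},e_\nu\rangle_{A'}$. If $i=0<j$, recursion at the third point writes it as a combination of the numbers $\langle\Omega,\mu,e_\nu\rangle_{A'}$. All of these vanish.

(b) Regard the coefficients of $\mathbf t$ as formal variables. Topological recursion says that the vector fields
\[\partial_{a\psi^{i+1}}-\sum_\nu\dl a\psi^i,e^\nu\dr_{\mathbf t}\,\partial_{e_\nu}\]
annihilate all two-point functions. Hence they annihilate both sides of the identity. A series annihilated by them is determined by its restriction to those $\mathbf t$ which do not involve $\psi$, and there $\tau(\mathbf t)=\mathbf t$. The identity is homogeneous, so it specializes to admissible $\mathbf t$.
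\end{proof}

\subsection{The virtual tangent class}

For $\mathbf k\in\cH$ put $\kappa(\mathbf k)=\pi_*\mathbf k_{k+1}$ on $\Mbar_k(A)$. A \emph{node term} is a class $\iota_*\mathbf e$ pushed forward from the locus of curves with a chosen node. Here $\mathbf e$ is a series in the cotangent classes $\psi_\pm$ of the two branches, with coefficients pulled back by evaluation at the node. A \emph{spine class} is a class of the form
\[\mathbf a_0+\mathbf a'_\infty+\sum_{\text{spine nodes}}\iota_*\mathbf e.\]
For equivariant sections of a fibration over $\bP^1$, the coefficients come from the fixed sets in the fibres over $0$ and $\infty$, and we allow one series $\mathbf e$ for each of these two fibres. The series are always required to be independent of the homology class and of the number of markings. A quotient map $q$ rescales $\psi_0,\psi_\infty,\psi_\pm$ and the divisors of spine nodes by constants. So the spine classes upstairs are the pullbacks of those downstairs.

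\begin{lma}\label{lma:RR}
\textup{(a)} There are series $\mathbf k,\mathbf m,\mathbf e$, independent of $k$ and $A$, such that on $\Mbar_k(A)$
\begin{equation}\label{eq:local}
\ch\Tv=\kappa(\mathbf k)+\sum_i\mathbf m_i+\sum_{\rm nodes}\iota_*\mathbf e.
\end{equation}

\textup{(b)} Let $q\colon\cZ'\to\cZ$ be as in \textup{(V3)}, where $\cZ'$ consists of $r$-symmetric curves. Let $\bT$ be the restriction to $\cZ'$ of the virtual tangent class of the problem with no symmetry imposed. For each character $\chi$ of $\Z/r$ there is a spine class $\sigma_\chi$ such that the isotypic part $\bT_\chi$ satisfies
\[\ch\bT_\chi=q^*(\ch\Tv_\cZ+\sigma_\chi).\]
\end{lma}

\begin{proof}
Let $\pi$ be the universal curve, $\omega_{\log}$ its logarithmic dualizing bundle, and $V$ the pullback of the vertical tangent bundle of the target. By the deformation theory of pointed curves, both $\Tv$ in (a) and $\bT$ in (b) equal
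\begin{equation}\label{eq:tangent}
R\pi_*(V-\omega_{\log}^{-1})+\sum_{\rm nodes}\iota_*(L_+^{-1}\otimes L_-^{-1}),
\end{equation}
plus a trivial line in the parametrized case.

The algebraic Riemann--Roch formulas apply to $V$, for the following reason. This bundle is fibrewise holomorphic. After a sufficiently ample twist it is generated by its fibrewise sections, and these form an equivariant vector bundle over $\varrho^{-1}(0)$, hence a quotient of a representation. So $V$ is pulled back under a continuous equivariant map to the variety of pairs consisting of $b\in B$ and a map from $C_b$ to a Grassmannian. In genus zero this variety is smooth over $B$.

Part (a) is now the usual Grothendieck--Riemann--Roch computation \cite{FP,CG}. The relative Todd class is $\psi/(e^\psi-1)$, with $\psi=c_1(\omega_{\log})$, plus universal terms supported on the markings and nodes.

For (b), note that the total space of the curve over the base of symmetric curves is smooth. The fixed set of any $\gamma\ne1$ in $\Z/r$ consists of $z_0$, $z_\infty$ and the spine nodes, with normal bundles $L_0^{-1}$, $L_\infty^{-1}$ and $L_+^{-1}\oplus L_-^{-1}$. The other nodes are permuted freely. Thus the Lefschetz--Riemann--Roch formula \cite{BFQ}, applied to \eqref{eq:tangent}, shows that $\sum_\chi\chi(\gamma)\ch\bT_\chi$ is a spine class. By Fourier inversion, so is each difference $\ch\bT_\chi-\ch\bT_1$, and we may project its coefficients to $\Q$. Finally, $\bT_1$ and $q^*\Tv_\cZ$ have the same index part. The tangent classes of the two bases differ only by terms at the spine nodes, since $q$ is a gerbe over a root stack along these divisors.
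\end{proof}

\section{Integrality and approximation}

Let $p$ be an odd prime, let $\Bbbk$ be obtained from $\Q_p$ by adjoining the $p$-th roots of unity, and let $\cO$ be its ring of integers.

\subsection{An integral fixed point formula}

By \cite[Lemma 1]{LT} there is a series $\lambda(L)=(L-1)+\cdots$ in $\Z_p[[L-1]]$ with
\[\lambda(L^p)=p\lambda(L)+\lambda(L)^p.\]
For $\zeta^p=1$ define series in $\Bbbk[[y]]$ by
\[\td_1(y)=\frac y{\lambda(e^y)},\qquad\td_\zeta(y)=\frac1{\lambda(\zeta e^y)}\quad(\zeta\ne1).\]
The functional equation gives $\lambda(e^y)\equiv y\bmod y^p$. It also shows that the $p$ distinct series $\lambda(\zeta e^y)$ are the roots of $X^p+pX-\lambda(e^{py})$, so that their product is $\lambda(e^{py})$. Therefore
\begin{equation}\label{eq:td}
\td_1\equiv1,\quad\prod_\zeta\td_\zeta\equiv\frac1p\pmod{y^{p-1}},\qquad\td_\zeta(0)^{p-1}=-\frac1p\quad(\zeta\neq1).
\end{equation}
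We regard each $\td_\zeta$ as a multiplicative characteristic class. If $h$ acts on a virtual bundle $V$ with eigenspaces $V_\zeta$, put $\ch_hV=\sum\zeta\ch V_\zeta$. If $h^p=1$, put also $\td_hV=\prod\td_\zeta(V_\zeta)$.

Let $\cZ$ be a compact moduli space, and let $g$ be a symmetry of its defining data with $g^p=1$, commuting with $K$. We allow $g=1$. Let $\cZ^g$ be the moduli space of triples $(C,u,h)$, where $h$ is an automorphism of the marked, possibly symmetric, curve $C$ with
\[u\circ h=g\circ u,\qquad h^p=1.\]
For a linear combination $V$ of $g$-equivariant bundles on $\cZ$ set
\[\chi^g(\cZ,V)=\int_{\cZ^g}\ch_hV\cdot\td_h\Tv.\]

\begin{prop}\label{prop:integral}
Suppose that no automorphism $h$ of order $p^2$ satisfies $u\circ h=g^j\circ u$ for some $(C,u)\in\cZ$ and some $j$. If $V$ has coefficients in $\Z_p$, then $\chi^g(\cZ,V)\in\cO$.
\end{prop}

\begin{proof}
Choose a chart which is equivariant for $K\times\Z/p$. By \cite[Proposition 4.30]{AMS1}, a chart which is fibrewise smooth over a smooth base becomes equivariantly smooth after stabilization by a representation. Its virtual tangent class is still $\Tv$. After a further stabilization the obstruction bundle is complex and $[\cT/K]$ is stably complex.

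Couple the Dirac operator of this orbifold to the Koszul class of the section, which has compact support, and to an equivariant bundle $V'$. The index is a virtual representation of $\Z/p$; it is the $K$-theoretic count of \cite{AMS2}. By the orbifold index theorem \cite{Ka,Ve}, the trace of $g$ on it is an integral over the fixed sets of all lifts $h$ of $g$. There the Koszul class contributes the Thom class of the invariant obstruction bundle, and replaces the tangent bundle by $\Tv$ in the integrand (cf.\ \cite{To}). By (V4), the trace is therefore
\begin{equation}\label{eq:kawasaki}
\int\ch_hV'\prod_{\zeta=1}\frac y{1-e^{-y}}\prod_{\zeta\ne1}\frac1{1-\zeta^{-1}e^{-y}}.
\end{equation}
Here we integrate over all $(C,u,h)$ with $u\circ h=g\circ u$, and $(\zeta,y)$ runs over the eigenvalues and Chern roots of $\Tv$, counted with sign. So \eqref{eq:kawasaki} lies in $\cO$ for every $\Z_p$-combination $V'$ of bundles.

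Write $\Tv=V_+-V_-$, where $V_+$ contains a faithful representation of $K\times\Z/p$. Let $Q$ be the product of the cyclotomic polynomials $\Phi_j$, over those $j$ which divide the order of some $h$ and are not powers of $p$ (so $j\neq1$). Then $Q(1)$ is prime to $p$, so $Q$ and $L^p-1$ are comaximal in $\Z_p[L]$. The series $U=(1-L^{-1})/\lambda(L)$ is a unit of $\Z_p[[L-1]]$. Hence for any $D$ there are $Q_\pm\in\Z_p[L]$ with
\[Q_\pm\equiv U^{\pm1}\bmod(L^p-1)^D,\qquad Q_+\equiv0\bmod Q^D.\]
Extend $Q_\pm$ multiplicatively from line bundles to vector bundles, as polynomials in exterior powers, and put $\Theta=Q_+(V_+)Q_-(V_-)$. Take $D>\dim\cT$.

If $h^p\ne1$, then by hypothesis the order of $h$ is not a power of $p$. Some eigenvalue of $h$ on $V_+$ is then a root of $Q$, so $\ch_h\Theta=0$. If $h^p=1$, then $\ch_h\Theta=\prod U(\zeta e^y)$. Thus \eqref{eq:kawasaki} for $V'=V\Theta$ equals $\chi^g(\cZ,V)$.
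\end{proof}

\subsection{An approximation lemma}

The next lemma is a variant of Greenberg's theorem \cite{Gr}. The important point is that $\theta$ is allowed to have arbitrary denominators.

\begin{lma}\label{lma:approx}
Let $f_1,\dots,f_s\in\Q[x][[T]]$ vanish at $x=0$. There are positive integers $m,c$ such that the following holds for all large $p$ and all $N\ge m$.

Let $\theta$ be a continuous $\Bbbk[[T]]$-algebra automorphism of $R$ which is the identity modulo $T^m$, and put $I_\theta=(\theta f_1,\dots,\theta f_s)$. Suppose that there are $\hat f_i\in\cO[x][[T]]$ with
\[\hat f_i\equiv f_i\bmod T^m,\qquad\hat f_i\in I_\theta+T^NR.\]
Then there is a point $x=\xi$ with coordinates in $\cO[[T]]$ at which every element of $I_\theta$ vanishes modulo $T^{N-c}$.
\end{lma}

\begin{proof}
Let $I=(f_1,\dots,f_s)\subset\Q[x][[T]]$, and let $l$ be the rank over $\Q((T))$ of $\partial f/\partial x$ at $x=0$. The minors of size $l+1$ of $\partial f/\partial x$ vanish at $x=0$. If they do not all lie in $I$, append them to the list $(f_i)$, and append the corresponding minors of $\partial\hat f/\partial x$ to $(\hat f_i)$. The hypotheses persist, by the chain rule and the Cauchy--Binet formula, and the conclusion becomes stronger. The ring is Noetherian, so after finitely many repetitions we may assume that all minors of size $l+1$ lie in $I$.

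Renumber so that $\Delta=\det(\partial f_i/\partial x_j)_{i,j\le l}$ has $\Delta(0)\ne0$. Then
\[\Q((T))[[x]]/(f_1,\dots,f_l)\]
is a power series ring in the variables $x_j$, $j>l$. In it, each partial derivative of each $f_i$ is a minor of size $l+1$ divided by $\Delta$. So the image of $I$ is a proper ideal closed under differentiation, and hence is zero. Now $\Q((T))[[x]]$ is the completion of the local ring of $\Q[x][[T]]$ at $(x)$. By faithful flatness there is $v\in\Q[x][[T]]$ with
\begin{equation}\label{eq:v}
v(0)\ne0,\qquad vI\subset(f_1,\dots,f_l).
\end{equation}

Choose $c$ at least as large as the $T$-orders of $\Delta(0)$ and $v(0)$, and such that $I\cap(T^j)\subset T^{j-c}I$ for all $j\ge c$. This is possible by the Artin--Rees lemma, and the inclusion persists in the flat extension $R$. Put $m=2c+1$. Take $p$ so large that the leading coefficient of $\Delta(0)$ is a $p$-adic unit.

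At $x=0$ the series $\hat f_1,\dots,\hat f_l$ are divisible by $T^{2c+1}$. Their Jacobian minor there is a unit of $\cO[[T]]$ times $T^{c'}$, with $c'\le c$. By Hensel's lemma \cite[III.4.5]{Bo} they have a common zero $\xi$ with coordinates in $T^{c+1}\cO[[T]]$. Moreover
\[\hat f_i-\theta f_i\in(I_\theta+T^NR)\cap T^mR\subset T^{c+1}I_\theta+T^NR.\]
Let $o$ be the least $T$-order at $\xi$ of an element of $I_\theta$; we may assume it is finite. For $i\le l$ the order of $(\theta f_i)(\xi)$ is at least $\min(o+c+1,N)$, while the order of $(\theta v)(\xi)$ is at most $c$. So \eqref{eq:v} gives $o+c\ge\min(o+c+1,N)$, that is, $o\ge N-c$.
\end{proof}

\section{Hamiltonian torsion and invariant sections}

Let $\phi\in\Ham(M,\omega)$ have order $d\ge2$, and put $\Gamma=\Z/d$. As $\phi$ is an isometry of some metric and $M$ is connected, the fixed set $M^\phi$ is a submanifold, and $d\phi\ne\mathrm{id}$ at each of its points. Let $\{\phi_s\}$ be the flow of a one-periodic Hamiltonian with $\phi_1=\phi$. Then $\phi_{s+1}=\phi_s\phi$, and $s\mapsto\phi_{ds}$ is a loop.

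\subsection{The fibration}\label{sec:fibration}

Consider the surface
\[S=\{(a,b,t)\in\bP^1\times\bP^1\times\C:\ ab=t,\ |t|<\tfrac34\},\]
on which the generator of $\Gamma$ acts by $(\eta a,\eta^{-1}b,t)$, with $\eta=e^{2\pi i/d}$. It consists of two disjoint outer regions $\{|a|\ge1\}$ and $\{|b|\ge1\}$, and a middle region. Take the trivial $M$-bundle over each region. Let the generator act on $M$ by $\phi^{-1}$ over the middle region and trivially over the outer ones. Glue by
\[y_{\rm out}=\phi_{ds}(y_{\rm mid})\quad\text{along $a=e^{2\pi is}$ and along $b=e^{-2\pi is}$}.\]
This gives a $\Gamma$-equivariant Hamiltonian fibration $Y\to S$. Over the sphere $t=\frac12$, the same formula with $2\pi s=\arg a$ is a trivialization in which $\Gamma$ acts trivially on $M$.

Choose an invariant almost complex structure on $Y$ which is compatible with $\omega$ on the fibres, makes the projection holomorphic, and is a product over $t=\frac12$. We make all choices over the closed disc $|t|\le\frac34$. The structure is then tamed by a coupling form plus a large K\"ahler form from $S$. By rational approximation, averaging and scaling, it is tamed by an invariant closed form $\Omega$ with integral class.

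Let $P\to\bP^1$ be the restriction of $Y$ to the sphere $b=t=0$, with coordinate $z=1/a$. The group $\Gamma$ acts trivially on the fibre over $0$, and through $\phi^{-1}$ on the fibre over $\infty$. We identify $M$, with its almost complex structure and the form $\Omega$, with the fibre over $0$. In Section \ref{sec:desc} we use this $\Omega$ and this $d$.

Let $\cZ_e$ be the moduli space of equivariant sections of $P$ of area $e$. Its domains are the parametrized $d$-symmetric curves with no further markings. The point $z_0$ maps to $M$, and $z_\infty$ maps to $M^\phi$.

Let $F$ be a component of $M^\phi$. As a representation of $\Gamma$, the tangent space of $M$ at a point of $F$ is $\bigoplus_i(T_\infty\bP^1)^{\otimes w_i}$, with $0\le w_i<d$. The sum $w_F=\sum w_i$ is positive. At a section through $F$ with vertical Chern number $c_v$,
\begin{equation}\label{eq:vdim}
\operatorname{vdim}\cZ_e=n+\frac{c_v-w_F}d.
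\end{equation}
Indeed the base has dimension zero, and the line bundle $\cO_{\bP^1}((w+dj)\infty)$ with $0\le w<d$ has invariant index $1+j$.

\subsection{A non-zero count}

\begin{prop}\label{prop:seidel}
There are $e$ and $\alpha\in H^*(M^\phi;\Q)$ with $\int_{\cZ_e}\mu_0\,\alpha_\infty\ne0$.
\end{prop}

\begin{proof}
Consider $d$-symmetric curves with two maps $a,b$ of degree one to $\bP^1$, taking $z_0$ to $(\infty,0)$ and $z_\infty$ to $(0,\infty)$. They form a $(\C^*)^2$-torsor over an open substack of the base of $d$-symmetric curves. Each of them maps to a conic $ab=t$, and we restrict to $|t|<\frac34$. Near $t=0$, the function $t$ is a unit times the product of the smoothing parameters of the nodes between the two parametrized components. So the divisor $t=0$ is a sum of products of two bases of parametrized curves.

Take the moduli space of equivariant lifts to $Y$ whose area equals that of a constant section over $t=\frac12$. Integrate $\mu_0$ times the pullback of the compactly supported point class of the $t$-disc. Over $t=\frac12$ there are only constant sections, and they are regular, so the result is $1$. Over $t=0$, property (V1) gives $\sum_e\int_{\cZ_e}\mu_0\,\alpha^{(e)}_\infty$. Here $\alpha^{(e)}\in H^*(M^\phi)$ is obtained by integrating over the sections of the other half. One of these terms is non-zero.
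\end{proof}

Let $e_0$ be the least $e$ for which such an $\alpha$ exists. For $e=e_0$ choose $\alpha$ homogeneous, supported on one component $F$, and of the largest possible degree. Put
\[n_0=\int_{\cZ_{e_0}}\mu_0\,\alpha_\infty\in\Q\setminus\{0\}.\]
By \eqref{eq:vdim}, the sections counted here have vertical Chern number
\begin{equation}\label{eq:positive}
c_v=w_F+d\deg\alpha>0.
\end{equation}

\begin{lma}\label{lma:spine}
Assume \eqref{H}, and let $\sigma$ be a product of homogeneous spine classes. Then
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\int_{\Mbar_2(A)}\mu_0\,\sigma=0$ for all $A\ne0$;
\item $\int_{\cZ_e}\mu_0\,\sigma=0$ for $e<e_0$;
\item $\int_{\cZ_{e_0}}\mu_0\,\alpha_\infty\,\sigma=0$ if $\deg\sigma>0$.
\end{enumerate}
\end{lma}

\begin{proof}
By (V1), each integral is a sum of products of two-point descendant integrals, obtained by cutting the spine into a chain. In (a), the first factor vanishes by Lemma \ref{lma:desc}(a).

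For sections, the cotangent classes on the parametrized factor are sums of divisors of spine nodes, so we can eliminate them by cutting further. If the chain has a factor over $0$, then its first factor vanishes by (V3) and Lemma \ref{lma:desc}(a). Otherwise the first factor has the form $\int_{\cZ_{e'}}\mu_0\,\alpha'_\infty$. It vanishes if $e'<e_0$. This is always so in (b), and it is so in (c) whenever there is a factor over $\infty$, since such a factor has positive area. In the remaining case $\deg\alpha'>\deg\alpha$, and the integral vanishes by the choice of $\alpha$.
\end{proof}

\section{Proof of the no-torsion theorem}

We assume \eqref{H} throughout this section. Put
\[\ell=e_0+1,\qquad\mathbf x=T^\ell\sum_\nu x_\nu e_\nu.\]
Let $p\equiv1\pmod d$ be a large prime. None of the data chosen so far depend on $p$.

\subsection{Removing the Todd class}

\begin{lma}\label{lma:heads}
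Let $p>n$, and let $\mathbf b\in T\cH$. There is an admissible $\mathbf t$ such that, for all $\mathbf a,\mathbf a'\in\cH$ and every spine class $\sigma$ without a term of degree zero,
\begin{equation}\label{eq:heads}
\sum_{A,k}\frac{T^{|A|}}{k!}\int_{\Mbar_{2+k}(A)}(\mu\mathbf a)_0\,\mathbf a'_\infty\,\mathbf b_1\cdots\mathbf b_k\,\td_1(\Tv)\,e^\sigma\ \in\ I(\mathbf t).
\end{equation}
If $\mathbf b\equiv\mathbf x\bmod T^j$ and $p$ is large in terms of $j$, then $\tau(\mathbf t)\equiv\mathbf x\bmod T^j$.
\end{lma}

\begin{proof}
By \eqref{eq:td}, the class $\log\td_1(\Tv)$ is a combination of the $\ch_i\Tv$ with $i\ge p-1$. So it has the form \eqref{eq:local}, with new series $\mathbf k,\mathbf m,\mathbf e$ of degrees at least $p$, $p-1$, $p-2$. In particular $\psi$ divides $\mathbf k$.

By the excess intersection formula, the exponential of the node terms is a sum over stable dual trees, weighted by the inverse order of the automorphism group. Each edge carries the class
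\[\frac{1-\exp(-(\psi_++\psi_-)\mathbf e)}{\psi_++\psi_-}.\]
The factor $e^\sigma$ changes only the series $\mathbf e$ on spine edges and the insertions at $z_0,z_\infty$. On the stratum of a tree, $\kappa(\mathbf k)$ is the sum of the same classes over the vertices.

At each vertex, $e^{\kappa(\mathbf k)}$ can be exchanged for extra marked points. Namely, for any product $\beta$ of insertions,
\[\int_{\Mbar_k(A)}\beta\,e^{\kappa(\mathbf k)}=\sum_{l\ge0}\frac1{l!}\int_{\Mbar_{k+l}(A)}\beta\,\mathbf u_{k+1}\cdots\mathbf u_{k+l},\qquad\mathbf u=\psi\,(1-e^{-\mathbf k/\psi}).\]
This is the identity of \cite{KMZ}. It follows formally from (V2) and the two relations
\[\psi_{k+1}\psi_i=\psi_{k+1}\pi^*\psi_i,\qquad\kappa(\mathbf k)=\pi^*\kappa(\mathbf k)+(\mathbf k/\psi)_{k+1}.\]

Apply (V1), and integrate out every branch attached to the spine by an edge. The sum over all such branches, with the edge class included, is a series $\mathbf r\in T\cH$ which does not depend on $\sigma,\mathbf a,\mathbf a'$. Set
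\[\mathbf t=\mathbf u+e^{\mathbf m}\mathbf b+\mathbf r.\]
Each spine vertex now has two distinguished points and any number of points carrying $\mathbf t$. We may include the constant vertices whose other points all carry $\mathbf u$. They contribute zero, because $\psi$ divides $\mathbf u$ and $\dim\Mbar_{0,2+l}=l-1$.

Hence the left side of \eqref{eq:heads} is a convergent sum, over chains, of products of two-point functions $\dl\cdot,\cdot\dr_{\mathbf t}$. The first factor of each product has an insertion $\mu\psi^i$, and so lies in $I(\mathbf t)$.

Modulo $T^j$, the series $\mathbf r$ involves only finitely many moduli spaces, independent of $p$, and each of its terms contains an edge class. So if $\mathbf b\equiv\mathbf x$, then all terms of $\mathbf t-\mathbf x$ modulo $T^j$ have degree at least $p-C$, with $C$ depending only on $j$. For large $p$ and dimension reasons, such terms do not contribute to $\tau(\mathbf t)$ modulo $T^j$. Finally $\tau(\mathbf x)=\mathbf x$.
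\end{proof}

\subsection{The integral series}

On a finite complex, $\ch$ identifies $K^0\otimes\Q$ with even rational cohomology. So for large $p$ we may regard any fixed finite set of even rational classes as elements of $K^0\otimes\Z_p$, and we do so. At a marked point put
\[\Psi=\sum_{j=1}^{p-1}\frac{(-1)^{j-1}}j(L-1)^j,\qquad\text{so that}\quad\ch\Psi\equiv\psi\bmod\psi^p.\]
To a generator $f=\dl\mu\psi^i,e_\nu\psi^j\dr_{\mathbf x}$ of $I(\mathbf x)$ we associate
\[\hat f=\sum_{|A|+k\ell<p\ell}\frac{T^{|A|}}{k!}\,\chi^1\big(\Mbar_{2+k}(A),\ (\mu\Psi^i)_0\,(e_\nu\Psi^j)_\infty\,\mathbf x_1\cdots\mathbf x_k\big).\]

Next let $P_p$ be the pullback of $P$ under $z\mapsto z^p$, with the pulled-back almost complex structure and form $\Omega$. It is tamed after adding an area form from $\bP^1$. Since $p\equiv1\pmod d$, the group $\Gamma$ acts on $P_p$, with the same numbers $w_F$. A generator $g$ of the deck group commutes with $\Gamma$ and acts trivially on the fibres over $0$ and $\infty$. Let $\cZ_{p,e,k}$ be the moduli space of $\Gamma$-equivariant sections of $P_p$ of area $e$ with $k$ marked free orbits. Each orbit has a $g$-invariant evaluation map to $P/\Gamma$.

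For a Hamiltonian fibration over $S^2$, restriction to the fibre is onto in rational cohomology \cite{LMP,Mc1}. By averaging, the $e_\nu$ extend from the fibre over $0$ to classes on $P/\Gamma$. Fix such extensions independently of $p$, and use them to extend $\mathbf x$. Put
\[\Xi=\sum_{e+k\ell<p\ell}\frac{T^e}{k!}\,\chi^g\big(\cZ_{p,e,k},\ \mu_0\,\alpha_\infty\,\mathbf x_1\cdots\mathbf x_k\big).\]

\begin{lma}\label{lma:series}
Fix $f$ and $m$. For large $p$, both $\hat f$ and $\Xi$ lie in $\cO[x,T]$, and $\hat f\equiv f\bmod T^m$.
\end{lma}

\begin{proof}
A non-trivial automorphism of a stable map moves a general point of some non-constant component. An automorphism of $p$-power order which commutes with $\Gamma$ fixes each marked orbit pointwise.

Suppose that $h$ has order $p^2$ and $u\circ h=g^j\circ u$. Applying the first remark to $h^p$, we see that a general point of some non-constant component has an orbit of size $p^2$. The map to $M$, or the induced map to $P$, is $h$-invariant. So its area is at least $p^2$, which is impossible for $p>\ell$. Since also $k<p$ in both sums, Proposition \ref{prop:integral} gives integrality.

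In the same way, a stable map to $M$ with an automorphism of order $p$ has area at least $p$. So only $h=1$ contributes to $\hat f$ modulo $T^m$. The virtual dimensions involved are bounded independently of $p$, and in these degrees $\td_1=1$ and $\ch\Psi=\psi$.
\end{proof}

\subsection{The fixed loci}

\begin{prop}\label{prop:fixed}
Fix $j$. For large $p$ there are an admissible $\mathbf t$, with $\tau(\mathbf t)\equiv\mathbf x\bmod T^j$, and an element $\gamma\in\Bbbk\setminus\cO$, such that for every generator $f$
\[\hat f\in I(\mathbf t)+T^{p\ell}R,\qquad\Xi-\gamma\,n_0\,T^{pe_0}\in I(\mathbf t)+T^{pe_0+1}R.\]
\end{prop}

\begin{proof}
We treat both series together, working modulo $T^{p\ell}$. Let $(C,u,h)$ be a point of one of the fixed loci. The automorphism $h$ fixes all marked points and all spine nodes.

\emph{Cutting the curve.} Cut $C$ at every fixed node where $h$ acts non-trivially on the smoothing line $L_+^{-1}\otimes L_-^{-1}$. These are exactly the nodes which cannot be smoothed equivariantly. So the pattern of pieces is locally constant, and the fixed base is a union of products of the bases of the pieces, divided by permutations.

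An uncut fixed node joins two components on which $h$ is the identity, or two components which $h$ rotates. Thus a piece is of one of two kinds. On a \emph{head}, $h$ is the identity. A \emph{stem} is a chain of rotated components, with freely permuted trees attached.

Consider a cut node, or a free $\Gamma$-orbit of cut nodes, mapping to $M'=M$ or $M'=M^\phi$. The class $\Tv$ is the sum of the classes of the two sides and of $L_+^{-1}\otimes L_-^{-1}-TM'$. So $\td_h\Tv$ is the product of the classes of the two sides and of
\[\td_\zeta(-\psi_+-\psi_-)/\td_1(TM'),\]
where $\zeta\neq1$ is the eigenvalue on the smoothing line. By (V1) we can integrate out, and sum over, everything attached to a given piece at such a node. This leaves a series in $\psi$ with coefficients in $H^{\rm ev}(M')\otimes R$, inserted at the node. The series does not depend on the area of the piece or on its other markings. We now sort the contributions by the piece that contains $z_0$.

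\emph{Case 1: this piece is a head.} Call an \emph{arm} a stable map to $M$ with a root marking, any number of markings carrying $\mathbf x$, and an automorphism of order $p$ which is non-trivial on the tangent line at the root. Let $\mathbf c$ be the series obtained by integrating out all arms. Arms have area at least $p$, so $\mathbf c\in T^p\cH$. Let $\mathbf t$ be given by Lemma \ref{lma:heads} for
\[\mathbf b=\mathbf x+\mathbf c.\]
It satisfies the required congruence.

For $\hat f$, the head has the point $z_0$, a second point which is $z_\infty$ or leads to $z_\infty$, and any number of points carrying $\mathbf x$ or an arm. Summing over the distributions of the labels and dividing by the permutations of the arms, we obtain a sum of the form \eqref{eq:heads} with $\sigma=0$. This includes the terms with $h=1$.

For $\Xi$, the parametrized component is rotated by $h$. So the head is a $d$-symmetric curve mapping invariantly to the fibre $M$ over $0$. Its arms come in free $\Gamma$-orbits, and such an orbit is the same thing as a single arm attached to the quotient curve. Hence the same series $\mathbf b$ occurs. By Lemma \ref{lma:RR}(b), the Todd class of the head is $q^*(\td_1(\Tv)e^\sigma)$ for a spine class $\sigma$. By (V3) we again obtain a sum of the form \eqref{eq:heads}.

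So in both cases the total contribution lies in $I(\mathbf t)$.

\emph{The Todd class of a stem.} Now let the piece containing $z_0$ be a stem. A rotated component has only two fixed points. So the chain of the stem runs along the spine, and the stem carries no further markings. It is a $p$-symmetric curve for $\hat f$, and a $dp$-symmetric curve for $\Xi$.

If it lies in $M$, its quotient is a point of some $\Mbar_2(A)$ with $A\ne0$, and it carries the factor $T^{p|A|}$. If it contains the parametrized component, its quotient by $h$ is a point of some $\cZ_e$, and it carries $T^{pe}$. So only $|A|<\ell$ and $e<\ell$ matter. For large $p$ these finitely many moduli spaces have virtual dimension less than $p-1$.

Let $\bT_\zeta$ be the eigenspaces of $h$ on the virtual tangent class of the stem. By Lemma \ref{lma:RR}(b), their Chern characters differ from $q^*\ch\Tv$ by spine classes. By \eqref{eq:td}, the sum of the series $\log(\td_\zeta(y)/\td_\zeta(0))$ vanishes modulo $y^{p-1}$. Therefore, in degrees below $p-1$,
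\begin{equation}\label{eq:stem}
\prod_\zeta\td_\zeta(\bT_\zeta)=\gamma\cdot q^*e^\sigma,\qquad\gamma=\prod_{\zeta\ne1}\td_\zeta(0)^{\rk\bT_\zeta},
\end{equation}
where $\sigma$ is a spine class without a term of degree zero. For sections, the degree zero part of Lemma \ref{lma:RR}(b) shows that $\gamma$ depends only on the virtual dimension and on the component of $M^\phi$ at the end of the stem.

\emph{Case 2: the piece is a stem in $M$.} By \eqref{eq:stem}, (V3) and Lemma \ref{lma:spine}(a), the contribution is zero. This proves the claim about $\hat f$.

\emph{Case 3: the piece is a stem containing the parametrized component.} If its quotient has area $e<e_0$, the contribution vanishes by \eqref{eq:stem}, (V3) and Lemma \ref{lma:spine}(b). Anything attached to the stem at a cut node over $\infty$ has positive area or carries $\mathbf x$, by stability, and so contributes a factor divisible by $T$.

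Modulo $T^{pe_0+1}$ we are therefore left with $e=e_0$, the stem being the whole curve. Here $\deg q=1$. By Lemma \ref{lma:spine}(c), only the degree zero term of \eqref{eq:stem} contributes, and we obtain $\gamma\,n_0\,T^{pe_0}$.

The pullback of a section with vertical Chern number $c_v$ has vertical Chern number $pc_v$. Formula \eqref{eq:vdim} for $P$ and for $P_p$ gives
\[\sum_{\zeta\ne1}\rk\bT_\zeta=\frac{(p-1)c_v}d.\]
By \eqref{eq:td}, the $p$-adic valuation of $\gamma$ is $-c_v/d$. It is negative by \eqref{eq:positive}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Suppose that $M$ has Hamiltonian torsion and satisfies \eqref{H}. Among the series $\dl\mu\psi^i,e_\nu\psi^j\dr_{\mathbf x}$ choose finitely many, $f_1,\dots,f_s$, which generate the same ideal of $\Q[x][[T]]$ as all of them. They vanish at $x=0$ by Lemma \ref{lma:desc}(a). Let $m,c$ be given by Lemma \ref{lma:approx}.

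Choose a prime $p\equiv1\pmod d$ with $p>c$, for which $n_0$ is a $p$-adic unit. Take it so large that $p\ell\ge m$, and that Lemma \ref{lma:approx}, Lemma \ref{lma:series} for each $f_i$, and Proposition \ref{prop:fixed} with $j=m+\ell$ all apply.

Write $\tau(\mathbf t)=T^\ell\sum\theta_\nu e_\nu$, so that $\theta_\nu\equiv x_\nu\bmod T^m$. The substitution $x_\nu\mapsto\theta_\nu$ is an automorphism $\theta$ of $R$, and Lemma \ref{lma:desc}(b) gives
\[I(\mathbf t)=(\theta f_1,\dots,\theta f_s).\]
By Lemma \ref{lma:series} and Proposition \ref{prop:fixed}, the series $\hat f_i$ satisfy the hypotheses of Lemma \ref{lma:approx} with $N=p\ell$. So there is a point $\xi$ with coordinates in $\cO[[T]]$ at which $I(\mathbf t)$ vanishes modulo $T^{p\ell-c}$. Since $p\ell-c\ge pe_0+1$, Proposition \ref{prop:fixed} yields
\[\Xi(\xi)\equiv\gamma\,n_0\,T^{pe_0}\pmod{T^{pe_0+1}}.\]
The left side has coefficients in $\cO$ by Lemma \ref{lma:series}, whereas $\gamma n_0\notin\cO$. This contradiction shows that \eqref{H} fails. \qed

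\end{document}
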